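\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rc}{\mathrm{Rc}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Zr}{Z_{\mathrm{reg}}}

\begin{document}

\title[Optimal estimates for the K\"ahler-Ricci flow]{Optimal volume and Green's function estimates for the K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Green's function method of Guo-Phong-Song-Sturm, as refined by W. Zhang and Y. Zhang, gives a Euclidean lower bound for the volume of balls along a volume-noncollapsing finite-time K\"ahler-Ricci flow, up to a logarithmic factor. We determine the volume of all balls, up to a constant, along every finite-time K\"ahler-Ricci flow on a compact K\"ahler manifold of dimension $n$. At time $t$, a ball of radius $r\le1$ has volume comparable to $r^{2m}\min\{r^2,T-t\}^{n-m}$, where $T$ is the singular time and $m$ is the dimension of the limit. We also prove a scale-invariant $L^1$ Poincar\'e inequality on all balls, uniformly up to the singular time. It follows that the time slices satisfy the isoperimetric and Sobolev inequalities with optimal exponents, and two-sided bounds for the heat kernel, Green's function and eigenvalues. The Gromov-Hausdorff limit is Ahlfors $2m$-regular, and every Type I blow-up limit has volume growth of order $2m$. The analytic estimates also hold for long-time solutions when the canonical bundle is semi-ample.
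\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Backgrounds and motivations}
Much of the analysis on manifolds with a Ricci curvature lower bound rests on two estimates: the Bishop-Gromov volume comparison and the Poincar\'e inequality on balls. Together they give the Sobolev inequality with the Euclidean exponent and the Li-Yau bounds for the heat kernel and Green's function. Along the K\"ahler-Ricci flow no uniform Ricci lower bound is available in general, and it is a basic problem to decide how much of this theory remains true.

We first fix some notation. Let $X$ be a compact connected K\"ahler manifold of dimension $n\ge2$, and let $\omega(t)$, $t\in[0,T)$, be the maximal solution of
\begin{equation}\label{KRF}
\partial_t\omega(t)=-\Ric(\omega(t)),\qquad \omega(0)=\omega_0 .
\end{equation}
We write $d_t$, $B_t(x,r)$ and $|\cdot|_t$ for distance, balls and volume at time $t$. The total volume is $V_t$ and the diameter is $D_t$. If $T<\infty$, the base-point-free theorem of Hacon-Xie \cite[Theorem 1.4]{HX} gives a holomorphic surjection with connected fibers onto a compact normal K\"ahler space $(Y,\theta_Y)$,
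\begin{equation}\label{pi}
\pi:X\to Y,\qquad [\omega_0]+2\pi T\,c_1(K_X)=[\pi^*\theta_Y].
\end{equation}
We set $m:=\dim Y$. Then $V_t$ is comparable to $(T-t)^{n-m}$, so the flow is volume-noncollapsing exactly when $m=n$.

Guo-Phong-Song-Sturm \cite{GPSS1,GPSS2} discovered that an integral bound on the volume density of a K\"ahler metric controls its Green's function, Sobolev constant and volumes of balls, with no curvature assumption (see also \cite{GT,V}). For an $L^p$ density their exponents miss the Euclidean ones by an arbitrary $\epsilon>0$. W. Zhang and Y. Zhang reduced this loss to a logarithm, and obtained the following for the flow.

\begin{theorem}\cite{ZZ1}\label{thm-zz}
Suppose that $T<\infty$ and $m=n$. For every $\epsilon>0$ there is $c>0$ such that for all $t\in[0,T)$, $x\in X$ and $r\in(0,1]$,
$$\frac{|B_t(x,r)|_t}{V_t}\ge\frac{c\,r^{2n}}{(1-\log r)^{2n+\epsilon}}.$$
If $T=\infty$, the same holds for the normalized metrics $(1+t)^{-1}\omega(t)$.
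\end{theorem}

The question behind \cite{ZZ1} is whether such estimates hold with no loss, since the exact exponent is what one needs to understand the limit spaces. The sequel \cite{ZZ2} gives the optimal estimates under an $L^1(\log L)^q$ density bound, where the volume exponent is still larger than $2n$. For long-time solutions with $K_X$ semi-ample, the bound $cr^{2n}$ is due to Jian-Song \cite{JS0}.

For finite-time solutions, Jian-Song \cite{JS1} recently proved that the scalar curvature satisfies $|R|\le C/(T-t)$. They deduced that the diameter is bounded and that $(X,d_t)$ converges to a metric space homeomorphic to $Y$ \cite{JS2}; for $m=n$, uniqueness of the limit is due to Li-Zhang \cite{LZ}. Two-sided Gaussian bounds for the heat equation coupled with the flow are given in \cite{H,ZZl}. The scalar curvature bound, however, controls a time slice only at radii $r\lesssim\sqrt{T-t}$, and this range shrinks to nothing at the singular time. To our knowledge, Theorem \ref{thm-zz} is the best available volume estimate for $\sqrt{T-t}\ll r\ll1$, and neither volume doubling nor a Poincar\'e inequality was known in that range.

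\subsection{Main results}
Constants below depend only on $(X,\omega_0)$ unless otherwise indicated, and $a\asymp b$ means $C^{-1}b\le a\le Cb$. Our first result gives the volume of every ball at every time, whether or not the flow collapses.

\begin{theorem}\label{thm-vol}
Suppose that $T<\infty$. For all $t\in[0,T)$, $x\in X$ and $r\in(0,1]$,
\begin{equation}\label{vol-law}
|B_t(x,r)|_t\asymp r^{2m}\min\{r^2,T-t\}^{n-m}.
\end{equation}
In particular $|B_t(x,r)|_t\asymp r^{2n}$ if the flow is volume-noncollapsing. Moreover, for all $0\le s\le t<T$ and $x,y\in X$,
\begin{equation}\label{dist-law}
d_t(x,y)\le C\left(d_s(x,y)+\sqrt{t-s}\right).
\end{equation}
\end{theorem}

Our second result says that both basic consequences of a Ricci lower bound hold uniformly along the flow. We write $u_B$ for the mean value of $u$ over $B$.

\begin{theorem}\label{thm-PI}
Suppose that $T<\infty$, or that $T=\infty$ and $K_X$ is semi-ample. There is $C>0$ such that for all $t\in[0,T)$ and $x\in X$, there hold
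\begin{itemize}
\item[(i)] (Relative volume comparison) for any $0<r_1\le r_2$,
$$\frac{|B_t(x,r_2)|_t}{|B_t(x,r_1)|_t}\le C\left(\frac{r_2}{r_1}\right)^{2n};$$
\item[(ii)] (Poincar\'e inequality) for any ball $B=B_t(x,r)$ and any $u\in W^{1,1}(B)$,
\begin{equation}\label{PI}
\int_B|u-u_B|\,dV_t\le Cr\int_B|\nabla u|\,dV_t .
\end{equation}
\end{itemize}
\end{theorem}

To state the analytic consequences, fix $t$. Let $H(x,y,\sigma)$ be the heat kernel of the fixed metric $\omega(t)$, and let $G$ be its Green's function with mean zero. Let $0=\lambda_0<\lambda_1\le\cdots$ be its eigenvalues, with $L^2(dV_t)$-orthonormal eigenfunctions $\phi_k$. Put $\mathcal G:=G-\inf G+D_t^2/V_t$.

\begin{theorem}\label{thm-geom}
Under the assumption of Theorem \ref{thm-PI}, the following hold with constants independent of $t\in[0,T)$ and $x,y\in X$.
\begin{itemize}
\item[(a)] (Local volume non-collapsing) For $r\le D_t$, we have $|B_t(x,r)|_t/V_t\ge c\,(r/D_t)^{2n}$.

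\item[(b)] (Isoperimetric and Sobolev inequalities) For $1\le p<2n$, $p^*=\frac{2np}{2n-p}$, any ball $B=B_t(x,r)$ and any $u\in W^{1,p}(B)$,
$$\left(\frac1{|B|_t}\int_B|u-u_B|^{p^*}dV_t\right)^{\frac1{p^*}}\le C_p\,r\left(\frac1{|B|_t}\int_B|\nabla u|^pdV_t\right)^{\frac1p}.$$

\item[(c)] (Heat kernel) For all $\sigma>0$,
$$\frac{c\,e^{-Cd_t(x,y)^2/\sigma}}{|B_t(x,\sqrt\sigma)|_t}\le H(x,y,\sigma)\le\frac{C\,e^{-cd_t(x,y)^2/\sigma}}{|B_t(x,\sqrt\sigma)|_t}.$$

\item[(d)] (Green's function) We have
$$\mathcal G(x,y)\asymp\int_{d_t(x,y)}^{2D_t}\frac{r\,dr}{|B_t(x,r)|_t}.$$
In particular $\mathcal G(x,y)\asymp d_t(x,y)^{2-2n}$ if $T<\infty$ and $m=n$. In all cases, $\Gamma:=V_tD_t^{-2}\mathcal G(x,\cdot)$ satisfies, for $\lambda>0$,
$$\frac{|\{\Gamma>\lambda\}|_t}{V_t}\le C\lambda^{-\frac n{n-1}},\qquad \frac{|\{D_t|\nabla\Gamma|>\lambda\}|_t}{V_t}\le C\lambda^{-\frac{2n}{2n-1}}.$$

\item[(e)] (Eigenvalues and eigenfunctions) For $k\ge1$,
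$$D_t^2\lambda_k\ge c\,k^{\frac1n},\qquad |\phi_k|^2_{L^\infty}\le CV_t^{-1}(D_t^2\lambda_k)^n.$$
If $T<\infty$, then for all $\lambda\ge1$,
$$\#\{k\ge0:\lambda_k\le\lambda\}\asymp\lambda^m\max\{1,(T-t)\lambda\}^{n-m}.$$
\end{itemize}
\end{theorem}

Thus, along the flow, the geometric estimates of \cite{GPSS1,GPSS2,ZZ1} hold with no loss. Summing (d) over dyadic levels bounds the mean value of $\Gamma^{\frac n{n-1}}/\bar h(\log(1+\Gamma))$ for every positive increasing $\bar h$ with $\int_1^\infty dv/\bar h(v)<\infty$. This is the integral bound singled out in \cite[Section 1.1]{ZZ1} as the best one could hope for.

The main step in the proof is a scale-invariant version of the base-point-free theorem (Theorem \ref{thm-chart}). Around every point, and at every scale $r$ up to a bounded factor, we realize $\pi$ by a proper holomorphic map $F$ to a ball in $\mathbb C^N$, with uniform bounds in the metric $r^{-2}\omega(T-r^2)$. The Schwarz lemma keeps $F$ Lipschitz at all later times. So $F$ carries information from time $T-r^2$, when the scale $r$ is controlled by scalar curvature, to times arbitrarily close to $T$. We construct $F$ at scales where the Nash entropy is almost constant, by transplanting functions from a singular shrinker. Here we use the theorem of Hallgren-Zhang \cite{HZ} that such shrinkers are Fano fibrations.

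Several of the ideas come from earlier work. The transplanting follows the method of Donaldson-Sun \cite{DS}, and the use of a Ricci potential as a local polarization is as in \cite{JST,JS2}. For smooth shrinkers, Li-Zhang \cite[Proposition 7.2]{LZ} identified the order of volume growth with the real dimension of the base of the Fano fibration, and J. Zhang \cite{Zj} used \cite{HZ} to obtain uniform estimates. Deriving a Poincar\'e inequality from non-degenerate Lipschitz maps at all scales is an idea of Semmes \cite{Se}. For $m=0$, a uniform isoperimetric inequality was proved by Tian-Zhang \cite{TZ}.

\begin{rem}
The finite-time results need no extra hypothesis on $X$ or $\omega_0$. They rely on the recent preprints \cite{HX,HZ,JS1,JS2}, through \eqref{pi} and the statements in Section \ref{sect-pre}. For $T=\infty$ we assume that $K_X$ is semi-ample, as the Abundance Conjecture predicts (a numerical form of this is announced in \cite{O}). We do not treat the nef case independently of abundance. In the semi-ample case the volume comparison goes back to \cite{JS0}, and our contribution is the Poincar\'e inequality and its consequences.
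\end{rem}

\subsection{Applications}
\subsubsection{The limit space}
Let $T<\infty$, and let $(Y,d_T)$ be the Gromov-Hausdorff limit of $(X,d_t)$ given by \cite[Theorem 1.2]{JS2}. Denote its $2m$-dimensional Hausdorff measure by $\mathcal H^{2m}$.

\begin{theorem}\label{thm-limit}
If $m\ge1$, then $\mathcal H^{2m}(B(y,r))\asymp r^{2m}$ for all $y\in Y$ and $r\in(0,1]$. In particular $(Y,d_T)$ has Hausdorff and Minkowski dimension $2m$. Moreover, $(Y,d_T,\mathcal H^{2m})$ supports an $L^1$ Poincar\'e inequality on balls.
\end{theorem}

\subsubsection{Singularity models}
The global invariant $m$ can be read off from any single blow-up.

\begin{theorem}\label{thm-blowup}
Let $T<\infty$, $t_i\to T$ and $x_i\in X$. Let $(Z,d,\mu)$ be a pointed measured Gromov-Hausdorff limit of $(X,(T-t_i)^{-1}\omega(t_i),x_i)$, equipped with their Riemannian volumes. Then
$$\mu(B(z,r))\asymp r^{2m}\qquad\text{for all }z\in Z,\ r\ge1.$$
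So $Z$ has Euclidean volume growth if and only if the flow is volume-noncollapsing. In that case every pointed measured limit of $(X,a_i\omega(t_i),x_i)$, for arbitrary $a_i\to\infty$, satisfies $\mu(B(z,r))\asymp r^{2n}$ for all $r>0$.
\end{theorem}

For example, $\mathbb P^1\times\mathbb C^{n-1}$ does not occur as a blow-up limit of a volume-noncollapsing flow, at any scale or sequence of base points.

\subsection{Organization of the remaining part}
\begin{itemize}
\item Section \ref{sect-pre} states the known results that we use.
\item Section \ref{sect-small} treats the scales controlled by scalar curvature and settles the case $T=\infty$.
\item Sections \ref{sect-chart} and \ref{sect-onchart} construct the holomorphic charts and prove estimates on one chart.
\item Section \ref{sect-main} combines the scales and proves Theorems \ref{thm-vol} and \ref{thm-PI}.
\item Sections \ref{sect-geom} and \ref{sect-app} prove Theorems \ref{thm-geom}, \ref{thm-limit} and \ref{thm-blowup}.
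\end{itemize}

\section{Preliminaries: heat kernels and singular shrinkers}\label{sect-pre}
We use the Riemannian metric $g=2\omega(\cdot,J\cdot)$. Then $\partial_tg=-2\Rc$, $\Delta=\mathrm{tr}_\omega\dd$, $R=\mathrm{tr}_\omega\Ric(\omega)$ and $dV=\frac{2^n}{n!}\omega^n$. For real $u$ we have $|\nabla u|^2=\sum_i|u_i|^2$ in an $\omega$-unitary frame. We write $\Box=\partial_t-\Delta$.

Consider a Ricci flow on a closed connected manifold $M$ of real dimension $2n$. Let $K(x,t;y,s)$, $s<t$, be the fundamental solution of $\Box$. Put
$$d\nu_{x,t;s}=K(x,t;\cdot,s)\,dV_s,\qquad P_{s,t}u(x)=\int_Mu\,d\nu_{x,t;s}.$$
Writing $K(x,t;\cdot,t-r^2)=(4\pi r^2)^{-n}e^{-f}$, the Nash entropy is $\cN_{x,t}(r^2)=\int f\,d\nu_{x,t;t-r^2}-n$. It is nonpositive and nonincreasing in $r$. For Lipschitz $u$, and for $\phi$ which is $1$-Lipschitz at time $s$, we have
\begin{equation}\label{grad}
|\nabla P_{s,t}u|\le P_{s,t}|\nabla u|,\qquad P_{s,t}(e^{\lambda\phi})\le e^{\lambda P_{s,t}\phi+\lambda^2(t-s)}.
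\end{equation}
The first inequality follows from Bochner's formula. It shows that the right hand side of the second is a supersolution of $\Box$, which proves the second.

\begin{theorem}\cite[Theorems 6.1, 7.2, 8.1, Proposition 3.12, Corollary 5.11]{B1}\label{thm-bamler}
Let $s=t-r^2$, and suppose that $|R|\le r^{-2}$ on $M\times[s,t]$. For any $x\in M$ the following hold, with constants depending only on $n$ and, in (1), on $\lambda$.
\begin{itemize}
\item[(1)] For each $\lambda\ge1$, $|B_t(x,\lambda r)|_t\asymp r^{2n}e^{\cN_{x,t}(r^2)}$.
\item[(2)] There is $z\in M$ with $\int d_s(z,\cdot)^2d\nu_{x,t;s}\le Cr^2$ and
$$K(x,t;y,s)\le Cr^{-2n}e^{-\cN_{x,t}(r^2)}e^{-d_s(z,y)^2/(Cr^2)}\quad\text{for all }y\in M.$$
\item[(3)] If $|R|\le r^{-2}$ also on $M\times[s-r^2,s]$, then
$$\cN_{x,s}(r^2)\le\cN_{x,t}(r^2)+C+\frac Cr\int d_s(x,\cdot)\,d\nu_{x,t;s}.$$
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm-known}
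Let $\omega(t)$ solve \eqref{KRF} with $T<\infty$, and let $0\le s<t<T$.
\begin{itemize}
\item[(1)] \cite[Theorem 1.1, Proposition 2.1]{JS1} We have $-C\le R\le C/(T-t)$ and $\pi^*\theta_Y\le C\omega(t)$.
\item[(2)] \cite{P} We have $\cN_{x,t}(t-s)\ge-C$.
\item[(3)] \cite[Theorem 1.1, Lemma 4.1]{JS2} We have $\int d_s(x,\cdot)^2d\nu_{x,t;s}\le C(t-s)$ and $D_t\le C$. If $m=0$, then $D_t\le C\sqrt{T-t}$ (Perelman).
\item[(4)] \cite[Lemma 3.1]{H} As a consequence of (1), for $s\ge\frac34T$,
$$\frac{c}{(t-s)^n}e^{-\frac{Cd_s(x,y)^2}{t-s}}\le K(x,t;y,s)\le\frac C{(t-s)^n}e^{-\frac{cd_s(x,y)^2}{t-s}}.$$
\end{itemize}
\end{theorem}

By (3) and \eqref{grad}, when $T<\infty$ we can fix $C_1\ge1$ such that
\begin{equation}\label{C1}
|P_{s,t}\phi-\phi|\le C_1\sqrt{t-s},\qquad d_s\le d_t+C_1\sqrt{t-s},
\end{equation}
for all $s<t<T$ and all $\phi$ which are $1$-Lipschitz at time $s$. For the second inequality, apply the first to $\phi=d_s(x,\cdot)$ and enlarge $C_1$.

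The next statement combines Bamler's compactness and structure theory \cite{B2,B3} with \cite[Theorems A, B, C and Sections 2.2, 2.3]{HZ}.

\begin{theorem}\label{thm-shrinker}
Let $(M_i,J_i,\omega_i(s))$, $s\in[-T_i,0]$, be compact K\"ahler-Ricci flows of dimension $n$ with $T_i\to\infty$. Let $x_i\in M_i$, and suppose that $\cN_{x_i,0}(r^2)$ converges to the same finite number $\cN_\infty$ for every $r>0$. Then a subsequence $\mathbb F$-converges to a metric soliton, whose time $-1$ slice $Z$ has the following properties.
\begin{itemize}
\item[(1)] $Z$ is a simply connected normal variety with log terminal singularities. It is the metric completion of a connected K\"ahler manifold $(\Zr,\omega_Z)$, its smooth locus. The singular set has Minkowski codimension at least $4$.
\item[(2)] There is a proper continuous function $f$ on $Z$, smooth on $\Zr$, with
$$\Ric(\omega_Z)+\dd f=\omega_Z,\qquad R+|\nabla f|^2=f-\cN_\infty,\qquad\int_{\Zr}(4\pi)^{-n}e^{-f}dV=1.$$
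The vector field $\nabla f$ is complete on $\Zr$.
\item[(3)] For any $s_i\to-1$ there are open embeddings $\Psi_i$ of an exhaustion of $\Zr$ into $M_i$, under which $J_i$, $\omega_i(s_i)$ and $K(x_i,0;\cdot,s_i)$ converge in $C^\infty_{loc}(\Zr)$ to $J_Z$, $\omega_Z$ and $(4\pi)^{-n}e^{-f}$.
\item[(4)] $Z$ is a polarized Fano fibration. In particular there is a proper morphism from $Z$ onto an affine variety $S$, equivariant for the compact torus generated by $J\nabla f$.
\end{itemize}
\end{theorem}

Finally we recall some standard consequences of covering and chaining arguments; see \cite[Sections 5.2, 5.3]{SC} and \cite[Chapter 9]{HK}.

\begin{lemma}\label{lem-standard}
On a closed connected Riemannian manifold, suppose that $|B(x,2r)|\le C_0|B(x,r)|$ for all $x$ and all $r\le\rho$.
\begin{itemize}
\item[(1)] There is $b=b(C_0)$ with $|B(x,kr)|\le e^{bk}|B(x,r)|$ for all $k\ge1$ and $r\le\rho$.
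\item[(2)] Suppose also that $\int_{B(x,r)}|u-u_{B(x,r)}|\le C_0r\int_{B(x,C_0r)}|\nabla u|$ for all smooth $u$, all $x$ and all $r\le\rho$. Then for each $\lambda\ge1$, \eqref{PI} holds on all balls of radius at most $\lambda\rho$, with a constant depending only on $C_0$ and $\lambda$.
\end{itemize}
\end{lemma}

\section{Estimates at the scalar curvature scale: proof of Theorem \ref{thm-PI} for $T=\infty$}\label{sect-small}
The estimates in this section are modeled on Bamler-Zhang \cite{BZ}, whose constants depend on an entropy bound (see also \cite{Hu}). We need constants that do not, because long-time solutions may collapse.

\begin{prop}\label{prop-small}
Consider a Ricci flow on a closed connected manifold $M$ of real dimension $2n$, with $|R|\le\rho^{-2}$ on $M\times[s-\rho^2,s+\rho^2]$. There is $C=C(n)$ such that for $0<r_1\le r\le\rho$,
\begin{itemize}
\item[(1)] $|B_s(x,r)|_s\le C(r/r_1)^{2n}|B_s(x,r_1)|_s$;
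\item[(2)] $d_s\le d_{s+r^2}+Cr$ and $d_{s+r^2}\le C(d_s+r)$;
\item[(3)] the Poincar\'e inequality \eqref{PI} holds on $B_s(x,r)$.
\end{itemize}
\end{prop}

\begin{proof}
Item (1), and doubling for radii at most $\rho$, follow from Theorem \ref{thm-bamler} (1) and the monotonicity of $\cN$.

\medskip\noindent\underline{Step 1: Lipschitz functions move slowly.}
We claim that if $s\le t_1<t_2\le s+\rho^2$ and $\phi$ is $1$-Lipschitz at time $t_1$, then
\begin{equation}\label{slow}
|P_{t_1,t_2}\phi-\phi|\le C\sqrt{t_2-t_1}.
\end{equation}
We may assume that $\phi$ is smooth. It suffices to show that $u=P_{t_1,t}\phi$ satisfies $|\Delta u|\le C(t-t_1)^{-1/2}$. By parabolic rescaling we may take $t_1=0$, $t=1$ and $|R|\le1$. Note that $|\nabla u|\le1$. We have
$$\Box\Delta u=2\langle\Rc,\nabla^2u\rangle,\qquad\Box|\nabla u|^2=-2|\nabla^2u|^2,\qquad\Box R=2|\Rc|^2.$$
So $\Phi=\pm\Delta u+|\nabla u|^2-R-2$ satisfies $\Box\Phi\le-|\nabla^2u|^2$. Where $\Phi\ge0$ this is at most $-\Phi^2/(2n)$. The maximum principle gives $\Phi\le2n$ at time $1$, and \eqref{slow} follows.

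\medskip\noindent\underline{Step 2: proof of (2).}
Put $t=s+r^2$, and apply \eqref{slow} to $\phi=d_s(x,\cdot)$. This gives $\int d_s(x,\cdot)\,d\nu_{x,t;s}\le Cr$. Together with \eqref{grad} it also gives $d_s\le d_t+Cr$. By Theorem \ref{thm-bamler} (1) and (3), for each $\lambda\ge1$,
\begin{equation}\label{voltime}
|B_s(x,\lambda r)|_s\le C_\lambda r^{2n}e^{\cN_{x,t}(r^2)}\le C_\lambda|B_t(x,r)|_t .
\end{equation}
The point $z$ in Theorem \ref{thm-bamler} (2) satisfies $d_s(x,z)\le Cr$. Hence
\begin{equation}\label{gauss}
K(x,t;y,s)\le C|B_s(x,r)|_s^{-1}e^{-d_s(x,y)^2/(Cr^2)}.
\end{equation}
Let $\gamma$ be a curve starting at $x$ whose length at time $s$ is at most $r$. Choose a maximal set of points $y_j\in\gamma$ that is $2r$-separated for $d_t$. The balls $B_t(y_j,r)$ are disjoint and lie in $B_s(x,Cr)$. By \eqref{voltime}, each has volume at least $c|B_s(x,Cr)|_s$. Since $dV_s\asymp dV_t$, their number is bounded. The balls $B_t(y_j,2r)$ cover the connected set $\gamma$, so $\gamma$ has $d_t$-diameter at most $Cr$. Subdividing a geodesic proves (2).

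\medskip\noindent\underline{Step 3: proof of (3).}
Unmarked distances, volumes and gradients refer to time $s$. Take $b$ from Lemma \ref{lem-standard} (1), and set
$$k_r(y,p)=|B(y,r)|^{-1}e^{-(2b+2)d(y,p)/r}.$$
For $r\le\rho$ and $\Lambda\ge0$, that lemma gives
\begin{equation}\label{kernel}
\int_{d(y,p)\ge\Lambda r}k_r(y,p)\,dV(p)\le Ce^{-\Lambda},\qquad\int_Mk_r(y,p)\,dV(y)\le C .
\end{equation}
It also gives $k_r(y',p)\le Ce^{Cd(y,y')/r}k_r(y,p)$.

For Lipschitz $u$, put $u_r=P_{s,s+r^2}u$ and $I_r(y)=\int k_r(y,\cdot)|\nabla u|\,dV$. By \eqref{grad} and \eqref{gauss}, the gradient of $u_r$ at time $s+r^2$ is at most $CI_r$. Integrating along a minimizing geodesic of that time and using (2), we get
\begin{equation}\label{ur}
|u_r(y)-u_r(z)|\le Cr\,e^{Cd(y,z)/r}I_r(y).
\end{equation}
For $r\le\rho/2$, integrate this in $z$ against $\nu_{y,s+4r^2;s+r^2}$. The exponential has bounded integral, by (2), \eqref{grad} and \eqref{slow}. So $|u_r(y)-u_{2r}(y)|\le CrI_r(y)$. Summing over $r_j=2^{-j}r$ and using \eqref{ur} once more, we obtain
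\begin{equation}\label{point}
|u(y)-u(z)|\le C\sum_{j\ge0}r_j\left(I_{r_j}(y)+I_{r_j}(z)\right)\qquad\text{if }d(y,z)\le r\le\rho.
\end{equation}

We now localize \eqref{point}. If $u(y)\ne u(z)$, normalize $u(y)=0$ and $u(z)=1$. Let $\chi$ be a cutoff equal to $1$ on $B(y,\Lambda r)$ and $0$ outside $B(y,(\Lambda+1)r)$, with $|\nabla\chi|\le1/r$. Apply \eqref{point} to $\chi\min\{u_+,1\}$. By \eqref{kernel}, the terms containing $\nabla\chi$ contribute at most $Ce^{-\Lambda}$. This is less than $\frac12$ for a suitable $\Lambda=\Lambda(n)\ge2$. Hence \eqref{point} remains true, with $2C$ in place of $C$, when the integrals $I_{r_j}$ are restricted to $B(y,(\Lambda+1)r)$.

Average over $y,z\in B:=B(x,r/2)$ and use the second inequality in \eqref{kernel}. The result is
$$\int_B|u-u_B|\,dV\le Cr\int_{B(x,(\Lambda+2)r)}|\nabla u|\,dV .$$
Lemma \ref{lem-standard} (2) now gives (3).
\end{proof}

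All our estimates are clear on compact subintervals of $[0,T)$, so we may always assume that $t$ is close to $T$.

\begin{proof}[Proof of Theorem \ref{thm-PI} for $T=\infty$]
When $K_X$ is semi-ample, $|R|\le C/(1+t)$ by \cite{ST}, and $D_t\le C\sqrt{1+t}$ by \cite{JS0}. For $t\ge1$, Proposition \ref{prop-small} therefore applies at time $t$ with $\rho=c\sqrt t\ge c'D_t$. Lemma \ref{lem-standard} extends its conclusions to all radii.
\end{proof}

\emph{From now until the end of Section \ref{sect-main} we assume $T<\infty$.} By Theorem \ref{thm-known} (1), Proposition \ref{prop-small} applies at any time $t\ge T/2$ with $\rho=c\sqrt{T-t}$. We combine it with Theorem \ref{thm-bamler} (1), the entropy bound and Lemma \ref{lem-standard}, and iterate its item (2) a bounded number of times. This gives the following.

\begin{cor}\label{cor-small}
For each $\lambda\ge1$ the following hold, with constants depending also on $\lambda$.
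\begin{itemize}
\item[(1)] If $r\le\lambda\sqrt{T-t}$, then $|B_t(x,r)|_t\asymp r^{2n}$, and \eqref{PI} holds on $B_t(x,r)$.
\item[(2)] If $s\le t$ and $T-s\le\lambda(T-t)$, then $dV_s\asymp dV_t$ and $d_t\le C(d_s+\sqrt{t-s})$.
\end{itemize}
\end{cor}

If $m=0$, then $D_t\le C\sqrt{T-t}$, and the corollary already proves Theorems \ref{thm-vol} and \ref{thm-PI}. \emph{So we also assume $m\ge1$.}

\section{Holomorphic charts at all scales}\label{sect-chart}
For small $r>0$ we consider the rescaled flow
$$\omega_s:=r^{-2}\omega(T+r^2s),\quad s\in[-2,0),\qquad\hat\omega:=\omega_{-1}.$$
Balls and volume for $\hat\omega$ are denoted by $\hat B(x,\rho)$ and $d\hat V$. Let $Y^\circ\subset Y_{\mathrm{reg}}$ be the set of regular values of $\pi$, and put $X^\circ=\pi^{-1}(Y^\circ)$. The complement of $X^\circ$ is a proper analytic subset. By \eqref{pi}, there is $\kappa>0$, independent of $r$, such that
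\begin{equation}\label{fiber}
\int_{\pi^{-1}(y)}\omega_s^{n-m}=\kappa|s|^{n-m}\qquad\text{for }y\in Y^\circ .
\end{equation}

A \emph{Ricci potential} on an open set is a smooth function $v$ with $\dd v=\hat\omega-\Ric(\hat\omega)$. We always extend it in time by $\partial_sv=n-|s|R$, starting from $s=-1$. Since $\partial_s\Ric(\omega_s)=\dd R$, we get
\begin{equation}\label{potential}
\dd v=\omega_s-|s|\Ric(\omega_s),\qquad\Box v=0,\qquad|\partial_sv|=|\Delta v|\le C .
\end{equation}

Fix $L:=6C_1$, with $C_1$ as in \eqref{C1}.

\begin{defn}\label{def-chart}
An \emph{$A$-chart at $(x,r)$} consists of an open set $\Omega\subset X$ which is a union of fibers of $\pi$, and a proper holomorphic map $F:\Omega\to\{\zeta\in\mathbb C^N:|\zeta|<2\}$, with the following properties. Here $\theta:=\dd|F|^2$.
\begin{itemize}
\item[(C1)] $\hat B(x,4L)\subset\{|F|<1\}$ and $\Omega\subset\hat B(x,A)$.
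\item[(C2)] $\theta\le A\omega_s$ on $\Omega$ for all $s\in[-1,0)$.
\item[(C3)] There is a Ricci potential $w$ on $\Omega$ with $|w|\le A$.
\item[(C4)] $\int_{\hat B(x,1)}\theta^m\wedge\hat\omega^{n-m}\ge A^{-1}$.
\end{itemize}
\end{defn}

The map $F$ is constant on the fibers of $\pi$. So $F$ and $\theta$ descend to the open set $\pi(\Omega)\subset Y$, and $\theta^{m+1}=0$.

\begin{theorem}\label{thm-chart}
There are $A\ge1$ and $r_0>0$ with the following property. For every $x\in X$ and $r\le r_0$, there is an $A$-chart at $(x,r')$ for some $r'\in[r,Ar]$.
\end{theorem}

We begin with two interior estimates. In the second one no bound on $v$ or $\nabla v$ is assumed.

\begin{lemma}\label{lem-interior}
There is $C_*$ such that the following hold for all small $r$ and all $z\in X$.
\begin{itemize}
\item[(1)] If $F:\hat B(z,C_*)\to\mathbb C^N$ is holomorphic and $|F|\le1$, then $\dd|F|^2\le C_*\omega_s$ at $z$ for all $s\in[-1,0)$.
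\item[(2)] Let $v$ be a Ricci potential and $\sigma$ a holomorphic function on $\hat B(z,C_*)$, with $\int_{\hat B(z,C_*)}|\sigma|^2e^{-v}d\hat V\le1$. Then
$$q:=|\sigma|^2e^{-v}\qquad\text{and}\qquad Q:=|\partial\sigma-\sigma\partial v|^2e^{-v}$$
are at most $C_*$ at $(z,-1)$.
\end{itemize}
\end{lemma}

\begin{proof}
All times refer to the rescaled flow. Let $\rho=P_{-2,s}d_{-2}(z,\cdot)$. Let $\eta=\chi(\rho)$, where $\chi$ is a smooth cutoff equal to $1$ on $(-\infty,4C_1]$ and $0$ on $[5C_1,\infty)$. By \eqref{grad} we have $|\nabla\eta|+|\Box\eta|\le C$. By \eqref{C1}, for all $s\in[-2,0)$, the function $\eta$ equals $1$ on $E':=B_{-2}(z,2C_1)$ and is supported in $E:=B_{-2}(z,7C_1)$. By Corollary \ref{cor-small} (2), all sets used below lie in $\hat B(z,C_*)$ if $C_*$ is large.

(1) Put $e=\mathrm{tr}_{\omega_s}\dd|F|^2$. Then $\Box|F|^2=-e$, $\Box e=-|\nabla\partial F|^2$ and $|\nabla e|^2\le e|\nabla\partial F|^2$. Hence $\Box(\eta^2e)\le Ce$, and
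$$\Box\left((s+2)\eta^2e+C'|F|^2\right)\le0$$
for a large $C'$. The maximum principle on $E$ proves (1).

(2) We first record a mean value inequality. Suppose that $\Phi>0$ and $\Box\log\Phi\le0$ on $E\times[-2,-1]$. Then $\Box\Phi\le-|\nabla\Phi|^2/\Phi$, so $\Box(\eta^2\Phi)\le C\Phi\,1_{E\setminus E'}$. For $y\notin E'$ and $s\in[-2,-1)$, \eqref{C1} gives $d_s(z,y)\ge1$. Hence $K(z,-1;y,s)\le C$ there, by Theorem \ref{thm-known} (4). Duhamel's formula gives
\begin{equation}\label{mean}
\Phi(z,-1)\le C\sup_{s\in[-2,-1]}\int_E\Phi\,dV_s .
\end{equation}

We may assume $\sigma\not\equiv0$. We compute where $\sigma\ne0$; the resulting inequalities for $q$ and $Q$ extend by continuity. Put $\ell=\log q$ and $\Theta=\dd v$. Then $\Box\ell=0$, $\ell_{i\bar j}=-\Theta_{i\bar j}$ and $Q=q|\nabla\ell|^2$. In particular $\Box\log(1+q)\le0$. By \eqref{potential}, the values of $q$ at different times are comparable. So \eqref{mean}, applied at each point of $E$, gives $1+q\le B$ on $E\times[-2,-1]$ for a uniform $B$.

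Next, $\Delta q=Q-q\Delta v$ and $|\nabla q|^2=qQ$. Multiplying the first identity by the square of a cutoff and integrating gives $\int_EQ\,dV_s\le C$ for each $s\in[-2,-1]$.

Set $a=\sqrt q\,|\ell_{ij}+\ell_i\ell_j|$ and $b=\sqrt q\,|\Theta|$. From $\Box|\nabla\ell|^2=-|\ell_{ij}|^2-|\Theta|^2$ we compute
$$\Box Q=-a^2-b^2+2q\,\Theta_{j\bar i}\ell_i\ell_{\bar j}\le-a^2-b^2+2|\Theta|Q,\qquad|\nabla Q|\le\sqrt Q\,(a+b).$$
Therefore
$$\Box\log(1+Q)\le2|\Theta|+\frac{2Qab-a^2-b^2}{(1+Q)^2}\le2|\Theta|+b^2\le1+B|\Theta|^2 .$$
On the other hand, by \eqref{potential},
$$\Box(|s|\Delta v)=-\Delta v+|s|\langle\Ric,\Theta\rangle=-|\Theta|^2.$$
So $\Phi=(1+Q)\exp(B|s|\Delta v-s)$ satisfies $\Box\log\Phi\le0$. Since $\Phi\asymp1+Q$, \eqref{mean} bounds $Q(z,-1)$.
\end{proof}

\begin{prop}\label{prop-seq}
Let $x_i\in X$, $\epsilon_i\to0$, $r_i\le\epsilon_i$ and $t_i\in[T-\epsilon_ir_i^2,T)$. Suppose that
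\begin{equation}\label{pinch}
\cN_{x_i,t_i}(\epsilon_ir_i^2)-\cN_{x_i,t_i}(\epsilon_i^{-1}r_i^2)\le\epsilon_i .
\end{equation}
Then along a subsequence there is an $A$-chart at $(x_i,r_i)$, with $A$ independent of $i$.
\end{prop}

\begin{proof}
We pass to subsequences freely. Let $\hat\omega_i$ be the metric $\hat\omega$ for $r=r_i$. Let $\rho_i$ be its distance function from $x_i$, and put $\hat B_i(\rho)=\{\rho_i<\rho\}$. By \eqref{pinch} and the entropy bound, Theorem \ref{thm-shrinker} applies to the flows $r_i^{-2}\omega(t_i+r_i^2s)$. Choose $s_i\to-1$ to correspond to the time $T-r_i^2$. We identify compact subsets of $\Zr$ with their images in $X$ under $\Psi_i$, so that $\hat\omega_i\to\omega_Z$.

\medskip\noindent\underline{Step 1: the regular part is almost all of each ball.}
Write $d\nu_i:=d\nu_{x_i,t_i;T-r_i^2}=(4\pi)^{-n}e^{-f_i}d\hat V$. Then $f_i\to f$ locally uniformly on $\Zr$. By Theorem \ref{thm-known} (4),
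\begin{equation}\label{fi}
c\rho_i^2-C\le f_i\le C\rho_i^2+C .
\end{equation}
In particular each compact subset of $\Zr$ lies in a ball $\hat B_i(\rho)$ of fixed radius.

The limit measure has mass one. So $\limsup_i\nu_i(X\setminus\cK)$ is as small as we like if the compact set $\cK\subset\Zr$ is large. Also $d\hat V\le C_\rho\,d\nu_i$ on $\hat B_i(\rho)$ by \eqref{fi}, and balls of radius $\delta\le1$ have volume at least $c\delta^{2n}$. We conclude:
\begin{itemize}
\item[$(*)$] For all $\rho,\delta>0$ there is a compact $\cK\subset\Zr$ such that, for large $i$, the set $\hat B_i(\rho)\setminus\cK$ has volume less than $\delta$, and every point of $\hat B_i(\rho)$ is within distance $\delta$ of $\cK$.
\end{itemize}
By \eqref{grad} and \eqref{C1}, $\int e^{\rho_i}d\nu_i\le C$. So \eqref{fi} and Fatou's lemma give
\begin{equation}\label{moments}
\int_{\Zr}(1+|f|)^ke^{-f}dV<\infty\qquad\text{for all }k .
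\end{equation}

\medskip\noindent\underline{Step 2: functions on the shrinker.}
The coordinate ring of $S$ is generated by finitely many eigenfunctions of the torus. Their pullbacks $h_1,\dots,h_N$ satisfy $\nabla f\cdot h_j=\beta_jh_j$ with $\beta_j\in\mathbb R$. The map $h=(h_1,\dots,h_N):Z\to\mathbb C^N$ is proper. Put $h_0=1$.

The scalar curvature bound passes to $\Zr$, so $f-C\le|\nabla f|^2\le f+C$. Hence the flow of $-\nabla f$ takes any point $z\in\Zr$ into the compact set $\{f\le C+1\}$ in time at most $\log(1+|f(z)|)$. It follows that $|h|\le C(1+|f|)^k$ for some $k$.

Now use \eqref{moments} and the fact that the singular set has codimension greater than $2$. For any compact $\cK\subset\Zr$ and any $\delta>0$ we obtain $\chi\in C_c^\infty(\Zr)$ with $0\le\chi\le1$, $\chi=1$ on $\cK$, and
\begin{equation}\label{cutoff}
\int_{\Zr}|\nabla\chi|^2(1+|h|^2)e^{-f}dV<\delta .
\end{equation}
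Indeed, one smooths the product of a cutoff in $f$ and a cutoff in the distance to the singular set.

We also need that $H^1(\Zr,\mathbb R)=0$. By normality and Braun's theorem \cite{Br}, each point of $Z$ has a neighborhood whose regular part is connected and has finite fundamental group. A closed $1$-form on $\Zr$ has a primitive on the regular part of each such neighborhood. By normality, the differences of these primitives extend to a locally constant cocycle on $Z$. This cocycle is a coboundary because $Z$ is simply connected. So the form is exact.

Consequently $d$ is injective on $1$-forms modulo exact forms, and its range is closed by de Rham's theorem. The open mapping theorem for Fr\'echet spaces gives, for each compact $\cK\subset\Zr$, a compact $\cK'\subset\Zr$ and constants $k,C$ with
\begin{equation}\label{derham}
\inf_{b\in C^\infty(\Zr,\mathbb R)}\|\alpha-db\|_{C^0(\cK)}\le C\|d\alpha\|_{C^k(\cK')}
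\end{equation}
for every real $1$-form $\alpha$. By using a cutoff, it is enough that $\alpha$ be defined near $\cK\cup\cK'$.

\medskip\noindent\underline{Step 3: transplanting the functions.}
We may assume that $\pi(x_i)$ converges. Let $W$ be a Stein neighborhood of the limit on which $\theta_Y$ has a potential, and put $U=\pi^{-1}(W)$. Then $U$ is a weakly pseudoconvex K\"ahler manifold. Since $\pi^*\theta_Y\le Cr_i^2\hat\omega_i$, for each $\rho$ it contains $\hat B_i(\rho)$ when $i$ is large.

By \eqref{pi}, the form $\hat\omega_i-\Ric(\hat\omega_i)$ is cohomologous to $r_i^{-2}\pi^*\theta_Y$. So there is a Ricci potential $v_i$ on $U$. The $L^2$ estimate \cite[Chapter VIII, Section 6]{D} says that every $\bar\partial$-closed $(0,1)$-form $\gamma$ with compact support in $U$ can be written as $\gamma=\bar\partial e$, with
\begin{equation}\label{L2}
\int_U|e|^2e^{-v_i}d\hat V\le\int_U|\gamma|^2e^{-v_i}d\hat V .
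\end{equation}

Let $d^c=\sqrt{-1}(\bar\partial-\partial)$ be taken in the complex structure of $X$, and put $\alpha_i=d^c(v_i-f)$. The shrinker equation shows that $d\alpha_i\to0$ in $C^\infty_{loc}(\Zr)$. Fix $\chi$ as in \eqref{cutoff}. By \eqref{derham} there are real functions $b_i$ with $\alpha_i-db_i\to0$ uniformly on the support of $\chi$. On that support, $G_i=\exp\frac12(v_i-f+\sqrt{-1}b_i)$ satisfies
$$|G_i|^2e^{-v_i}=e^{-f},\qquad G_i^{-1}\bar\partial G_i\to0\ \text{ uniformly}.$$
Also $\bar\partial h_j\to0$ there. Hence $\limsup_i\int|\bar\partial(\chi h_jG_i)|^2e^{-v_i}d\hat V\le\delta$ for $0\le j\le N$.

Correct $\chi h_jG_i$ to a holomorphic function using \eqref{L2}. Then let $\delta\to0$ and let $\cK$ exhaust $\Zr$ along a diagonal sequence. We obtain holomorphic functions $\sigma_{i,0},\dots,\sigma_{i,N}$ on $U$ with
\begin{equation}\label{sigma}
\int_U|\sigma_{i,j}|^2e^{-v_i}d\hat V\le C,\qquad\sigma_{i,j}/G_i\to h_j\ \text{ in }L^2_{loc}(\Zr).
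\end{equation}

\medskip\noindent\underline{Step 4: proof of (C1)--(C3).}
Fix $\rho>0$. By Lemma \ref{lem-interior} (2), the functions $|\sigma_{i,j}|e^{-v_i/2}$ and their gradients are uniformly bounded on $\hat B_i(\rho+1)$ for large $i$. As $\rho$ is arbitrary, \eqref{sigma} implies that $|\sigma_{i,0}|e^{-v_i/2}\to e^{-f/2}$ locally uniformly on $\Zr$.

By \eqref{fi}, $e^{-f/2}\ge c_\rho>0$ on $\cK\cap\hat B_i(\rho+1)$ for large $i$, and $c_\rho$ does not depend on $\cK$. Apply $(*)$ with $\delta$ much smaller than $c_\rho$. It follows that $|\sigma_{i,0}|e^{-v_i/2}\ge c_\rho/2$ on all of $\hat B_i(\rho)$ for large $i$. Thus, on every ball of fixed radius and for large $i$,
$$w_i:=v_i-\log|\sigma_{i,0}|^2\qquad\text{and}\qquad F_i:=\left(\frac{\sigma_{i,1}}{\sigma_{i,0}},\dots,\frac{\sigma_{i,N}}{\sigma_{i,0}}\right)$$
are a uniformly bounded Ricci potential and a uniformly bounded holomorphic map.

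By Lemma \ref{lem-interior} (1), $F_i$ satisfies the inequality in (C2) on each such ball, with a constant independent of $i$. In particular its gradient is uniformly bounded there. With \eqref{sigma} this gives $F_i\to h$ locally uniformly on $\Zr$. By elliptic regularity the convergence holds in $C^1_{loc}(\Zr)$.

Multiplying $h$ and all $F_i$ by one small constant, we may assume $|F_i|<1$ on $\hat B_i(4L)$. Since $h$ is proper, $f$ is bounded on $\{|h|\le4\}$. By \eqref{fi} we can therefore fix $\rho>4L$ such that, for every compact $\cK\subset\Zr$ and large $i$, we have $|h|>4$ on $\cK\cap\{\rho_i\ge\rho-1\}$. By $(*)$ and the gradient bound,
\begin{equation}\label{sphere}
|F_i|\ge3\quad\text{on }\{\rho_i=\rho\}\quad\text{for large }i.
\end{equation}
Put $\Omega_i=\hat B_i(\rho)\cap\{|F_i|<2\}$. By \eqref{sphere}, $F_i$ maps $\Omega_i$ properly to $\{|\zeta|<2\}$.

The functions $\sigma_{i,j}$ are constant on the fibers of $\pi$. So a fiber meeting $\Omega_i$ cannot meet $\{\rho_i=\rho\}$. Being connected, it lies in $\hat B_i(\rho)$, and hence in $\Omega_i$. Thus $\Omega_i$ is a union of fibers, and (C1)--(C3) hold with a constant independent of $i$.

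\medskip\noindent\underline{Step 5: proof of (C4).}
The map $F_i$ descends to a proper holomorphic map on $\pi(\Omega_i)$. Its fibers are compact analytic subsets of the Stein space $W$, hence finite. So its image is an analytic subset of $\{|\zeta|<2\}$ of pure dimension $m$, and it meets $\{|\zeta|<1\}$. Put $\theta_i=\dd|F_i|^2$. Lelong's lower bound for the volume of analytic sets and \eqref{fiber} give
$$\int_{\Omega_i}\theta_i^m\wedge\hat\omega_i^{n-m}=\kappa\int_{\pi(\Omega_i)}\theta_i^m\ge c>0 .$$
The integrand on the left is at most $C\hat\omega_i^n$. By $(*)$, a definite part of the integral comes from a fixed compact subset of $\Zr$. Hence $dh$ has rank at least $m$ at some point of $\Zr$. Since $\Zr$ is connected, this holds on a dense open set.

By $(*)$ again, along a subsequence $\hat B_i(1)$ contains a fixed nonempty open set $O\Subset\Zr$. Therefore
$$\liminf_i\int_{\hat B_i(1)}\theta_i^m\wedge\hat\omega_i^{n-m}\ge\int_O(\dd|h|^2)^m\wedge\omega_Z^{n-m}>0 .$$
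Proposition \ref{prop-seq} is proved.
\end{proof}

\begin{rem}
Since $dF_i$ has rank at most $m$, Step 5 also shows that $\dim S=\dim Y$ for every shrinker arising in Proposition \ref{prop-seq}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm-chart}]
Arguing by contradiction from Proposition \ref{prop-seq}, we find a small $\epsilon>0$ with the following property. If $r'\le\epsilon$, $t\in[T-\epsilon r'^2,T)$ and
$$\cN_{x,t}(\epsilon r'^2)-\cN_{x,t}(\epsilon^{-1}r'^2)\le\epsilon,$$
then there is an $\epsilon^{-1}$-chart at $(x,r')$.

Given $(x,r)$, take $t=T-\epsilon r^2$ and consider $r'=\epsilon^{-k}r$ for $k=0,1,2,\dots$. The intervals $[\epsilon r'^2,\epsilon^{-1}r'^2]$ have disjoint interiors, and $\cN_{x,t}$ is monotone with values in $[-C,0]$. So the entropy condition holds for some $k\le\lceil C/\epsilon\rceil$. If $r_0$ is small, all of these radii are at most $\epsilon$.
\end{proof}

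\section{Estimates on a chart}\label{sect-onchart}
In this section we fix an $A$-chart $(\Omega,F)$ at $(x,r)$, with $A$ as in Theorem \ref{thm-chart}, and we write $\hat B(\rho)=\hat B(x,\rho)$. The time $s\in[-1,0)$ is arbitrary. No constant depends on $x$, $r$, $s$ or $N$.

\begin{lemma}\label{lem-vol}
We have $\int_\Omega\omega_s^n\ge c|s|^{n-m}$ and $\int_{\hat B(L)}\omega_s^n\le C|s|^{n-m}$.
\end{lemma}

\begin{proof}
By (C2), \eqref{fiber} and (C4),
$$A^m\int_\Omega\omega_s^n\ge\int_\Omega\theta^m\wedge\omega_s^{n-m}=|s|^{n-m}\int_\Omega\theta^m\wedge\hat\omega^{n-m}\ge A^{-1}|s|^{n-m}.$$

For the upper bound, \eqref{potential} and (C3) show that $w$ stays bounded in time, and that $\partial_s(\omega_s/|s|)=s^{-2}\dd w$. Hence on $\Omega$,
$$\omega_s=|s|\hat\omega+\dd\varphi,\qquad\varphi:=|s|\int_{-1}^s\frac{w(s')}{s'^2}\,ds',\qquad|\varphi|\le C .$$
For $i+j+k=n$, put
$$I_{i,j,k}(\rho)=\int_{\{|F|<\rho\}}\omega_s^i\wedge(|s|\hat\omega)^j\wedge\theta^k .$$
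Let $1\le\rho<\rho'=\rho+\frac1{2n}<2$. Choose a cutoff $\eta$ depending only on $|F|^2$, equal to $1$ on $\{|F|\le\rho\}$ and supported in $\{|F|<\rho'\}$. It has compact support because $F$ is proper, and $-C\theta\le\dd\eta\le C\theta$. Integration by parts gives, for $i\ge1$,
$$I_{i,j,k}(\rho)\le I_{i-1,j+1,k}(\rho')+C\,I_{i-1,j,k+1}(\rho').$$
Apply this $n$ times and use $\theta^{m+1}=0$. We obtain
$$I_{n,0,0}(1)\le C\sum_{k=0}^m|s|^{n-k}\int_\Omega\hat\omega^{n-k}\wedge\theta^k\le C|s|^{n-m},$$
where the last step uses (C1), (C2) and Corollary \ref{cor-small}.
\end{proof}

Put $\cJ:=\theta^m\wedge\hat\omega^{n-m}/\hat\omega^n$, so that $0\le\cJ\le A^m$. The next lemma says that the set where $F$ is nearly degenerate cannot separate the ball.

\begin{lemma}\label{lem-jac}
For every $\delta>0$ there is a Lipschitz function $\eta:\hat B(L)\to[0,1]$ with
$$\eta\le C_\delta\,\cJ,\qquad\int_{\hat B(L)}\left(1-\eta+|\nabla\eta|\right)d\hat V\le\delta .$$
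\end{lemma}

\begin{proof}
All quantities refer to $\hat\omega$. Since $w$ and $\Delta w$ are bounded on $\hat B(4L)$, we have $\int_{\hat B(3L)}|\nabla w|^2\le C$. Let $\psi$ be a cutoff equal to $1$ on $\hat B(2L)$ and supported in $\hat B(3L)$. Stokes' theorem applied to $\psi^2(\dd w)^2\wedge\hat\omega^{n-2}$ gives
$$\int\psi^2|\dd w|^2\le\int\psi^2(\Delta w)^2+C\int\psi|\nabla\psi||\nabla w||\dd w| .$$
Since $\Ric=\hat\omega-\dd w$, it follows that $\int_{\hat B(2L)}|\Ric|^2\le C$.

Up to a constant factor, $\cJ$ is the sum of the squared norms of the holomorphic forms $dF_{j_1}\wedge\dots\wedge dF_{j_m}$. So Bochner's formula gives $\Delta\log(\cJ+\epsilon)\ge-C|\Ric|$ for every $\epsilon\in(0,1)$. The nonnegative function
$$\ell=\log\left(1+\log\frac{A^m+1}{\cJ+\epsilon}\right)$$
therefore satisfies $|\nabla\ell|^2\le C|\Ric|-\Delta\ell$. Multiplying by the square of a cutoff and integrating, we get $\int_{\hat B(L)}|\nabla\ell|^2\le C$.

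By (C4), $\cJ\ge c$ on a subset of $\hat B(1)$ of volume at least $c$, and there $\ell\le C$. The Poincar\'e inequality of Corollary \ref{cor-small} then gives $\int_{\hat B(L)}\ell\le C$. These bounds do not depend on $\epsilon$.

Take $\eta=(1-\ell/\Lambda)_+$ and $\epsilon=\frac12\exp(1-e^\Lambda)$. The integral in the statement is at most $C/\Lambda$, which is at most $\delta$ for large $\Lambda$. Where $\eta>0$ we have $\cJ\ge\epsilon$, so $\eta\le\cJ/\epsilon$.
\end{proof}

For $u\in C^\infty(X)$, let $\bar u$ be its average along the fibers of $\pi$ with respect to $\omega_s^{n-m}$. This is a bounded smooth function on $Y^\circ$, which we also regard as a function on $X^\circ$. If $m=n$ it is just $u$. The next lemma estimates $\bar u$ at time $-1$ in terms of $u$ at time $s$.

\begin{lemma}\label{lem-osc}
Let $\delta>0$, and call a subset of $\hat B(L)$ \emph{large} if its $\hat\omega$-volume is at least $\delta$. Let $a,b\in\mathbb R$.
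\begin{itemize}
\item[(1)] If $|\bar u-a|\ge b$ on a large set, then
$$b\le C_\delta|s|^{m-n}\int_\Omega|u-a|\,\omega_s^n.$$
\item[(2)] If $\bar u\le a$ on a large set and $\bar u\ge b$ on a large set, then
$$b-a\le C_\delta|s|^{m-n}\int_\Omega|\nabla u|_{\omega_s}\omega_s^n .$$
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{fiber} and (C2),
$$\int_\Omega|\bar u-a|\,\cJ\hat\omega^n\le|s|^{m-n}\int_\Omega|u-a|\,\theta^m\wedge\omega_s^{n-m}\le C|s|^{m-n}\int_\Omega|u-a|\,\omega_s^n .$$
Together with Lemma \ref{lem-jac}, applied with $\delta/2$, this proves (1).

For (2), we first show that
\begin{equation}\label{transfer}
\int_{\Omega\cap X^\circ}|\nabla\bar u|_{\hat\omega}\,\cJ\hat\omega^n\le C|s|^{m-n}\int_\Omega|\nabla u|_{\omega_s}\omega_s^n .
\end{equation}
Since $\omega_s$ is closed, on $Y^\circ$ we have $\kappa|s|^{n-m}d\bar u=\pi_*(du\wedge\omega_s^{n-m})$. Let $O\subset\pi(\Omega)\cap Y^\circ$ be the open set where $\theta>0$ and $d\bar u\ne0$. The integrand on the left of \eqref{transfer} vanishes outside $\pi^{-1}(O)$.

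On $O$, let $\beta=*_\theta d\bar u/|d\bar u|_\theta$, a $(2m-1)$-form of unit length for $\theta$. By (C2) at time $-1$ we have $|\nabla\bar u|_{\hat\omega}\le C|d\bar u|_\theta$. By (C2) at time $s$ we have $|\pi^*\beta|_{\omega_s}\le C$. So the left hand side of \eqref{transfer} is at most
$$C\int_Od\bar u\wedge\beta=\frac C{\kappa|s|^{n-m}}\int_{\pi^{-1}(O)}du\wedge\pi^*\beta\wedge\omega_s^{n-m}\le C|s|^{m-n}\int_\Omega|\nabla u|_{\omega_s}\omega_s^n .$$
This proves \eqref{transfer}.

Assume $a<b$. Take $\eta$ from Lemma \ref{lem-jac} with a parameter $\delta'\le\delta/4$, and put
$$\psi=\eta\cdot\min\left\{\frac{(\bar u-a)_+}{b-a},1\right\}.$$
This function is bounded and locally Lipschitz outside an analytic set. Its gradient is integrable by \eqref{transfer}. As the analytic set has real codimension at least $2$, we have $\psi\in W^{1,1}(\hat B(L))$.

Now $\psi=0$ on a set of volume at least $\delta$, and $\psi\ge\frac12$ on a set of volume at least $\delta/2$. The Poincar\'e inequality for $\hat\omega$ on $\hat B(L)$ gives
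$$\frac\delta8\le C\int_{\hat B(L)}|\nabla\psi|\,d\hat V\le C\delta'+\frac{C_{\delta'}}{b-a}\int_{\Omega\cap X^\circ}|\nabla\bar u|_{\hat\omega}\,\cJ\hat\omega^n .$$
Choose $\delta'$ with $C\delta'\le\delta/16$, and apply \eqref{transfer}.
\end{proof}

\section{Volume estimate and Poincar\'e inequality: proof of Theorems \ref{thm-vol} and \ref{thm-PI}}\label{sect-main}
We return to the original flow. Fix $t$ with $\tau:=T-t$ much smaller than $r_0^2$. Put
$$d\mu=\tau^{m-n}dV_t,\qquad t_r=T-r^2,\qquad E_\lambda(x,r)=B_{t_r}(x,\lambda r).$$
Gradients of $u$ are taken at time $t$.

Let $\sqrt\tau\le r\le r_0$. Take the chart $\Omega$ at $(x,r')$ given by Theorem \ref{thm-chart}, where $r\le r'\le Ar$. The time $t$ corresponds to $s=-\tau/r'^2\in[-1,0)$, and
\begin{equation}\label{scaling}
|s|^{m-n}\omega_s^n\asymp r^{-2m}d\mu,\qquad|\nabla u|_{\omega_s}\asymp r|\nabla u| .
\end{equation}
By Corollary \ref{cor-small} (2), there is a uniform $A_1$ with $\Omega\subset E_{A_1}(x,r)$. By \eqref{C1} and the choice $L=6C_1$,
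\begin{equation}\label{inside}
E_1(y,\rho)\subset B_{t_{r'}}(x,Lr')\qquad\text{if }d_{t_r}(x,y)\le2C_1r\text{ and }\rho\in\{r,r/2\}.
\end{equation}
Lemma \ref{lem-vol} therefore gives
\begin{equation}\label{Evol}
\mu(E_{A_1}(x,r))\ge cr^{2m},\qquad\mu(E_\lambda(x,r))\le C_\lambda r^{2m}\quad\text{for all }\lambda\ge1 .
\end{equation}
The upper bound is obtained first for $\lambda=1$. In general, Corollary \ref{cor-small} (1) shows that $E_\lambda(x,r)$ is covered by at most $C_\lambda$ sets $E_1(y,r)$.

It remains to compare the sets $E_\lambda(x,r)$ with balls at time $t$. This and the Poincar\'e inequality both follow from the next estimate. Let $u^*(x)$ be the mean value of $u$ over $B_t(x,\sqrt\tau)$.

\begin{prop}\label{prop-chain}
There is a uniform $A_2\ge A_1$ with the following property. If $\sqrt\tau\le r\le r_0$ and $d_{t_r}(x,y)\le2C_1r$, then for every $u\in C^\infty(X)$,
\begin{equation}\label{chain}
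|u^*(x)-u^*(y)|\le C\sum_\rho\rho^{1-2m}\left(\int_{E_{A_2}(x,\rho)}|\nabla u|\,d\mu+\int_{E_{A_2}(y,\rho)}|\nabla u|\,d\mu\right).
\end{equation}
The sum is over the numbers $\rho=2^{-j}r$, $j\ge0$, with $\rho\ge\sqrt\tau$.
\end{prop}

\begin{proof}
Let $\bar u$ be the fiber average of $u$ with respect to $\omega(t)^{n-m}$. It is unchanged by rescaling the metric. Let $M(x,r)$ be a median of $\bar u$ on $E_1(x,r)$ with respect to $dV_{t_r}$.

Let $y$ and $\rho$ be as in \eqref{inside}. Each of the sets $\{\bar u\le M(y,\rho)\}$ and $\{\bar u\ge M(y,\rho)\}$ fills at least half of $E_1(y,\rho)$. By Corollary \ref{cor-small} and \eqref{inside}, both halves are large in the chart at $(x,r')$, with a uniform $\delta$. So Lemma \ref{lem-osc} and \eqref{scaling} give, for every $a\in\mathbb R$,
\begin{align}
|M(x,r)-a|&\le Cr^{-2m}\int_{E_{A_1}(x,r)}|u-a|\,d\mu,\label{M1}\\
|M(x,r)-M(y,\rho)|&\le Cr^{1-2m}\int_{E_{A_1}(x,r)}|\nabla u|\,d\mu .\label{M2}
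\end{align}
These inequalities hold for every center $x$ and every scale $r\in[\sqrt\tau,r_0]$.

Let $\rho_0\in[\sqrt\tau,2\sqrt\tau)$ be the last scale in the sum. By Corollary \ref{cor-small} (2) and \eqref{C1}, for suitable uniform $C$ and $A_2$,
$$E_{A_1}(x,\rho_0)\subset B_t(x,C\sqrt\tau)\subset E_{A_2}(x,\rho_0).$$
Apply \eqref{M1} with $a=u^*(x)$, followed by the Poincar\'e inequality of Corollary \ref{cor-small} on the middle ball. This gives
$$|M(x,\rho_0)-u^*(x)|\le C\rho_0^{1-2m}\int_{E_{A_2}(x,\rho_0)}|\nabla u|\,d\mu .$$
The same holds at $y$. Now apply \eqref{M2} to consecutive terms of the sequence
$$M(x,\rho_0),\ M(x,2\rho_0),\ \dots,\ M(x,r),\ M(y,r),\ \dots,\ M(y,\rho_0).$$
Adding these estimates proves \eqref{chain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-vol}]
Apply \eqref{chain} to smooth approximations of $u=d_t(x,\cdot)$ with $|\nabla u|\le2$. By \eqref{Evol}, the right hand side is at most $C\sum\rho\le Cr$. So $d_{t_r}(x,y)\le2C_1r$ implies $d_t(x,y)\le Cr$. Subdividing a geodesic gives
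\begin{equation}\label{forward}
d_t\le C(d_{t_r}+r)\qquad\text{for }\sqrt\tau\le r\le r_0 .
\end{equation}
This proves \eqref{dist-law} when $s\ge t_{r_0}$ and $T-s\ge2\tau$, since then $T-s\le2(t-s)$. The case $T-s\le2\tau$ is Corollary \ref{cor-small} (2). The case $s\le t_{r_0}$ follows because the metrics on $[0,t_{r_0}]$ are uniformly equivalent.

By \eqref{C1} and \eqref{forward}, there is a uniform $C_2\ge1$ such that for $\sqrt\tau\le r\le r_0$,
\begin{equation}\label{sandwich}
B_t(x,r)\subset E_{2C_1}(x,r),\qquad E_{A_2}(x,r)\subset B_t(x,C_2r).
\end{equation}
With \eqref{Evol}, this gives $\mu(B_t(x,r))\asymp r^{2m}$ for $C_2\sqrt\tau\le r\le r_0$, which is \eqref{vol-law} in that range. For $r\le C_2\sqrt\tau$ use Corollary \ref{cor-small} (1). For $r_0\le r\le1$ use the case $r=r_0$ and $V_t\le C\tau^{n-m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-PI} for $T<\infty$]
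The right hand side of \eqref{vol-law}, divided by $r^{2n}$, is nonincreasing in $r$. Balls of radius at least $1$ have volume comparable to $V_t$. This proves (i).

For (ii), recall that $D_t\le C$. By Lemma \ref{lem-standard} and Corollary \ref{cor-small}, it is enough to prove
\begin{equation}\label{weakPI}
\int_B|u-u_B|\,d\mu\le Cr\int_{B_t(x_0,Cr)}|\nabla u|\,d\mu
\end{equation}
for smooth $u$ and $B=B_t(x_0,r)$ with $\sqrt\tau\le r\le r_0/2$.

Choose a maximal $\sqrt\tau$-separated subset of $B$. The balls of radius $2\sqrt\tau$ about its points have bounded overlap. Applying Corollary \ref{cor-small} (1) on each of them and summing, we get
$$\int_B|u-u^*|\,d\mu\le C\sqrt\tau\int_{B_t(x_0,3r)}|\nabla u|\,d\mu .$$
By \eqref{C1}, Proposition \ref{prop-chain} applies at scale $2r$ to all $x,y\in B$. Theorem \ref{thm-vol} gives $\mu(B_t(z,C_2\rho))\le C\rho^{2m}$ for all $z$ and all $\rho\ge\sqrt\tau$. So \eqref{sandwich} and Fubini's theorem give
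\begin{align*}
\frac1{\mu(B)}\int_B\int_B|u^*(x)-u^*(y)|\,d\mu\,d\mu&\le C\sum_\rho\rho^{1-2m}\int_B\left(\int_{B_t(x,C_2\rho)}|\nabla u|\,d\mu\right)d\mu(x)\\
&\le C\Big(\sum_\rho\rho\Big)\int_{B_t(x_0,Cr)}|\nabla u|\,d\mu .
\end{align*}
Since $\sum\rho\le4r$, the last two estimates imply \eqref{weakPI}. Theorem \ref{thm-PI} is proved.
\end{proof}

\section{Geometric estimates: proof of Theorem \ref{thm-geom}}\label{sect-geom}
Apart from the last assertion of (e), the estimates to be proved are scale-invariant. So we first normalize $D_t=1$ and drop the subscript $t$.

\medskip\noindent\underline{Items (a)--(c).}
Item (a) is a special case of Theorem \ref{thm-PI} (i). On a complete Riemannian manifold, the two estimates of Theorem \ref{thm-PI} imply (b) by \cite[Theorem 5.1, Corollary 9.8]{HK}. In particular the $L^2$ Poincar\'e inequality holds on all balls, and $\lambda_1\ge c$. By the theorem of Grigor'yan and Saloff-Coste \cite{Gr}, \cite[Section 5.4]{SC}, doubling and the $L^2$ Poincar\'e inequality imply (c).

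\medskip\noindent\underline{Item (d).}
We have $G=\int_0^\infty(H-V^{-1})\,d\sigma$. By (c) and $\lambda_1\ge c$, we have $|H-V^{-1}|\le CV^{-1}e^{-c\sigma}$ for $\sigma\ge1$. Thus $G=\int_0^1H\,d\sigma+O(V^{-1})$, and $-C/V\le\inf G\le0$. Since also $\mathcal G\ge V^{-1}$, we get
$$\mathcal G(x,y)\asymp\int_0^1H(x,y,\sigma)\,d\sigma+\frac1V\asymp\int_d^2\frac{r\,dr}{|B(x,r)|},\qquad d=d(x,y).$$
The last step uses (c); by doubling, the range $\sigma\le d^2$ contributes at most $Cd^2/|B(x,d)|$. The formula for $m=n$ then follows from \eqref{vol-law}.

Put $\beta=|B(x,d)|/V$. By (a),
$$\Gamma(y)\le C\int_0^\infty\frac{r\,dr}{\max\{\beta,r^{2n}\}}\le C\beta^{-\frac{n-1}n}.$$
So $\{\Gamma>\lambda\}$ lies in a closed ball about $x$ of volume at most $CV\lambda^{-\frac n{n-1}}$.

Testing $-\Delta\Gamma=V\delta_x-1$ against $\min\{\Gamma,a\}$ gives $\int_{\{\Gamma\le a\}}|\nabla\Gamma|^2dV\le aV$. Hence
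$$V^{-1}|\{|\nabla\Gamma|>\lambda\}|\le a\lambda^{-2}+Ca^{-\frac n{n-1}}.$$
The choice $a=\lambda^{\frac{2n-2}{2n-1}}$ finishes (d).

\medskip\noindent\underline{Item (e).}
By (a), (c) and $\lambda_k\ge c$,
$$\sum_{j\le k}\phi_j(x)^2\le e\,H(x,x,\lambda_k^{-1})\le CV^{-1}\lambda_k^n .$$
This bounds $\phi_k$, and integration over $X$ gives $k\le C\lambda_k^n$.

Finally, let $T<\infty$ and return to the original scale. Put
$$\mathsf N(\lambda)=\#\{k\ge0:\lambda_k\le\lambda\},\qquad\Xi(\lambda)=\lambda^m\max\{1,(T-t)\lambda\}^{n-m}.$$
By (c) and \eqref{vol-law}, $\sum_ke^{-\lambda_k/\lambda}\asymp\Xi(\lambda)$ for $\lambda\ge1$. This gives $\mathsf N(\lambda)\le C\,\Xi(\lambda)$. For an integer $a\ge1$ it also gives
$$c\,\Xi(\lambda)\le\mathsf N(a\lambda)+\sum_{j\ge a}e^{-j}\mathsf N((j+1)\lambda)\le\mathsf N(a\lambda)+C\,\Xi(\lambda)\sum_{j\ge a}e^{-j}(j+1)^n .$$
For a large uniform $a$, we conclude that $\mathsf N(a\lambda)\ge c'\,\Xi(a\lambda)$ for all $\lambda\ge1$. On $[1,a]$ the lower bound follows from $\mathsf N\ge1$. Theorem \ref{thm-geom} is proved. \qed

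\section{Applications to limit spaces}\label{sect-app}

\begin{proof}[Proof of Theorem \ref{thm-limit}]
Along some sequence $t_i\to T$, the probability measures $V_{t_i}^{-1}dV_{t_i}$ converge to a measure $\mu$ on $(Y,d_T)$ in the measured Gromov-Hausdorff sense. Letting $t_i\to T$ in \eqref{vol-law} with $r$ fixed gives $\mu(B(y,r))\asymp r^{2m}$. The usual covering argument then shows that $\mu\asymp\mathcal H^{2m}$, and that the number of $r$-balls needed to cover $Y$ is comparable to $r^{-2m}$.

By Keith's theorem \cite{K}, a uniform $L^1$ Poincar\'e inequality passes to measured Gromov-Hausdorff limits of uniformly doubling spaces. It is also preserved when the measure is replaced by a comparable one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-blowup}]
By \eqref{vol-law}, a ball of radius $r$ in the metric $(T-t_i)^{-1}\omega(t_i)$ has volume comparable to $r^{2m}$ whenever $1\le r\le(T-t_i)^{-1/2}$. If $m=n$, a ball of radius $r\le\sqrt{a_i}$ in the metric $a_i\omega(t_i)$ has volume comparable to $r^{2n}$. The constants do not depend on $i$ or on the center, so both estimates pass to the limit.
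\end{proof}

\end{document}
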